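\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\head}[1]{\par\vspace{0.45cm}\noindent{\bf #1}}
\newcommand{\stat}[1]{\par\vspace{0.28cm}\noindent{\bf #1}}
\newcommand{\pf}{\par\vspace{0.15cm}\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\par\vspace{0.25cm}}

\begin{document}

\title{On the topological invariance of the Godbillon--Vey class\\ for actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

A homeomorphism that conjugates two smooth actions on the circle need not respect their differentiable data. Navas \cite{Na14} turned this into a method. Using topological conjugacies, which change the multipliers of periodic points along the way, he deforms every $C^1$ action of a finitely generated nilpotent group into an action by rotations. He also points out that resilient orbits obstruct such a deformation.

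Resilient orbits are also the source of the main invariant of smooth actions. An action $\rho$ of a group $\Gamma$ by $C^2$ circle diffeomorphisms has a {\em Godbillon--Vey class} $\gv(\rho)\in H^2(\Gamma;\RR)$, represented by the Bott--Thurston cocycle \cite{Bo}
$$(f,g)\longmapsto \int_{\mathrm S^1}\log Dg\;\, d\log D(fg).$$
This class can vary continuously with the action \cite{Th}, and by a theorem of Duminy it vanishes when there is no resilient orbit (see \cite{CC,HL}). Since it is built from derivatives, one is led to an old problem of foliation theory (see \cite{Gh89}), which Navas asks for group actions in \cite{Na18}:

\vspace{0.15cm}

\noindent{\em -- Can a topological conjugacy between two smooth actions change the Godbillon--Vey class?}

\vspace{0.15cm}

We show that it cannot, from class $C^3$ on. All homeomorphisms below preserve orientation.

\stat{Theorem A.} Let $\rho_0$ and $\rho_1$ be actions of a group $\Gamma$ by $C^3$ circle diffeomorphisms. If they are topologically conjugate, then $\gv(\rho_0)=\gv(\rho_1)$.

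\vspace{0.28cm}

Invariance was known for conjugacies of class $C^1$, by Raby \cite{Ra}, and for conjugacies that are absolutely continuous together with their inverse, by Hurder and Katok \cite{HK}. For surface group actions of maximal Euler number, it follows from the rigidity theorem of Ghys \cite{Gh93}. For certain locally non-discrete groups of real-analytic diffeomorphisms, the conjugacy is automatically smooth \cite{ER}. In the opposite direction, Ghys \cite{Gh87} extended the class to the piecewise $C^2$ setting and showed that it is {\em not} a topological invariant there. To our knowledge, Theorem A is new for $C^\infty$ actions as well.

The difficulty comes from singular conjugacies. They do occur, for instance between different Fuchsian actions of a surface group, or between smooth models of Thompson's group \cite{GS}. Our second result says that, when the class is nonzero, the Fuchsian examples are essentially the only conjugacies that are nowhere smooth. We write $\PSL^{(k)}$ for the $k$-fold cover of $\PSL(2,\RR)$, acting on the $k$-fold cover of the projective line.

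\stat{Theorem B.} Let $h$ be a homeomorphism conjugating two $C^3$ circle actions $\rho_0,\rho_1$ of a finitely generated group, with $\gv(\rho_0)\neq0$. Then either $h$ is a $C^1$ diffeomorphism on a nonempty invariant open set, or there is $k\geq1$ such that each $\rho_i$ is $C^3$ conjugate to an action whose image is a discrete cocompact subgroup of $\PSL^{(k)}$.

\vspace{0.28cm}

Neither discreteness nor expansion is assumed here, and the actions may have exceptional minimal sets or elements that are the identity on intervals. The statement may be compared with Deroin's classification of the locally discrete expanding groups of analytic diffeomorphisms \cite{De}.

The proof goes as follows. The Godbillon--Vey number is the mean transverse Lyapunov exponent of a volume-preserving flow along the leaves of the suspension (\S I). The open set where the conjugacy is differentiable contributes the same amount to both actions (\S II). Outside this set the action is discrete in a suitable sense (\S III), and the flow defines a locally finite measure at infinity on each leaf (\S IV). If this measure vanishes, so does the contribution. If it does not, there is an invariant projective structure (\S V), and the action is Fuchsian (\S VI). We do not treat actions that are only $C^2$, nor foliations other than suspensions; see \S VII.

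%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\head{I. On the Godbillon--Vey number as a mean exponent.}
Every class in $H_2(\Gamma;\ZZ)$ is the image of the fundamental class of a closed connected oriented surface $\Sigma$ of positive genus under a homomorphism $\pi_1(\Sigma)\to\Gamma$. If $\Gamma$ is finitely generated, we can add handles to make this homomorphism onto. So we assume that $\Gamma=\pi_1(\Sigma)$, with actions that need not be faithful, and we have to compare two numbers.

Through the conjugacy, we view $\rho_0$ and $\rho_1$ as a single action on a topological circle $X$. The two Lebesgue measures become measures $m_0,m_1$ on $X$, and each defines a coordinate in which the action is $C^3$. In the coordinate of $m_i$, we write $\partial_i$ for the derivation, $D_i\gamma$ for the derivative of $\gamma$, and $N_i\gamma:=\partial_i\log D_i\gamma$. We write $\cS\gamma$ for the Schwarzian derivative in the coordinate of $m_0$. Let $R\subset X$ be the set of points near which the change of coordinates is a $C^1$ diffeomorphism. It is open and invariant.

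Fix a Riemannian metric on $\Sigma$. Let $P$ be its universal cover, $\Omega\subset P$ a fundamental polygon, and $M:=(P\times X)/\Gamma$ the suspension. For an invariant Borel set $B\subset X$, put $M_B:=(P\times B)/\Gamma$. Choose a compactly supported smooth function $\chi_0\geq 0$ on $P$ with $\sum_\gamma\chi_0(\gamma p)=1$, and define
$$A_i(p,x):=\sum_{\gamma\in\Gamma}\chi_0(\gamma p)\log D_i\gamma(x),\qquad w_i:=e^{A_i},\qquad s_i:=\partial_iA_i,\qquad \sigma:=\partial_0s_0-\tfrac12s_0^2 .$$
We abbreviate $s:=s_0$. The chain rule gives
\begin{equation}\label{equiv}
\begin{aligned}
w_i(p,x)&=w_i(\gamma p,\gamma x)\,D_i\gamma(x),\\
s_i(p,x)&=s_i(\gamma p,\gamma x)\,D_i\gamma(x)+N_i\gamma(x),\\
\sigma(p,x)&=\sigma(\gamma p,\gamma x)\,D_0\gamma(x)^2+\cS\gamma(x).
\end{aligned}
\end{equation}
The lengths $|I|_{i,p}:=\int_Iw_i(p,\cdot)\,dm_i$ thus satisfy $|\gamma I|_{i,\gamma p}=|I|_{i,p}$. If $\gamma p\in\Omega$, then $w_i(p,x)\asymp D_i\gamma(x)$, where $\asymp$ means equality up to a bounded factor.

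From now on, $d$ acting on a function of $(p,x)$ is the differential {\em in the variable $p$ only}. By \eqref{equiv}, the forms $dA_i$, $w_i^{-1}ds_i$ and $w_0^{-2}d\sigma$ descend to the compact space $M$. Hence
\begin{equation}\label{bounds}
|dA_i|\leq C,\qquad |ds_i|\leq Cw_i,\qquad |d\sigma|\leq Cw_0^2 .
\end{equation}
For an invariant Borel set $B$, put
$$\GV_{ij}(B):=\int_{M_B}dA_i\wedge ds_j\;dm_j .$$
In the coordinate of $m_i$, the suspended foliation is defined by the form $w_i\,dx$, and its Godbillon--Vey form is $-dA_i\wedge ds_i\wedge dx$. Therefore $\GV_{ii}(X)$ is the value of $\gv(\rho_i)$ on $\Sigma$, up to a universal nonzero factor \cite{Bo}. We must prove that $\GV_{00}(X)=\GV_{11}(X)$.

The forms $dA_i$ are continuous and of bounded variation in $x$. For fixed $p$, integration by parts gives
\begin{equation}\label{parts}
\int_a^b dA_1\wedge ds_0\;dm_0-\int_a^b dA_0\wedge ds_1\;dm_1=\big[\,dA_1\wedge dA_0\,\big]_a^b .
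\end{equation}
In particular, $\GV_{10}(X)=\GV_{01}(X)$.

We now read these integrals dynamically, in the spirit of Thurston's helical wobble \cite{Th}. For fixed $x$, define a vector field $Z$ on $P$ by requiring that
$$dF\wedge ds=dF(Z)\,w_0\,\area\qquad\mbox{for every function }F.$$
It is bounded, it is tangent to the level curves of $s(\cdot,x)$, and it preserves $w_0\,\area$. It descends to $M$, where its flow preserves the finite measure $\vol:=w_0\,\area\otimes m_0$. By Birkhoff's theorem, the limits $\lambda_i:=\lim_{t\to\pm\infty}A_i(p(t),x)/t$ exist along almost every orbit $(p(t),x)$, and
\begin{equation}\label{mean}
\GV_{i0}(B)=\int_{M_B}\lambda_i\;d\vol .
\end{equation}
We shall use the recurrence theorem of Atkinson \cite{At} in the following form: along almost every orbit with $\lambda_i=0$, the function $A_i(p(t),x)$ is bounded on some sequence $t\to+\infty$, and on some sequence $t\to-\infty$.

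Let $H:=\{\lambda_0\neq0\}\subset M$. On $H$ we reverse time wherever $\lambda_0>0$, so that $w_0(p(t),x)$ always decays as $t\to+\infty$. The numbers $\lambda_i$ keep their original signs. We denote by $\gamma_t$ the element of $\Gamma$ with $\gamma_tp(t)\in\Omega$. The first lemma is the classical estimate of Schwartz and Sacksteder.

\stat{Lemma (on distortion).} {\em For every $\kappa$ there are $\delta>0$ and $C_\kappa$ with the following property. Suppose that a path in $P$ goes from $\Omega$ to $\gamma^{-1}\Omega$, and that the integral of $w_i(\cdot,x)$ along it is at most $\kappa$. Then, for every $y$ at $m_i$-distance at most $\delta$ from $x$, the ratio $w_i(\cdot,y)/w_i(\cdot,x)$ stays in $[1/2,2]$ along the path, and $|N_i\gamma(y)|\leq C_\kappa$.}

\pf As long as this ratio stays in $[1/2,2]$ for all such $y$, the bounds \eqref{bounds} give $|s_i|\leq C(1+\kappa)$ and $w_i\leq C(1+\kappa)$. For small $\delta$, it follows that $|A_i(\cdot,y)-A_i(\cdot,x)|\leq1/2<\log 2$. By continuity, the condition holds along the whole path. The bound on $N_i\gamma$ then follows from \eqref{equiv}. \eop

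\stat{Lemma (on zooms).} {\em For almost every $(p,x)\in H$, the limit
$$\Delta(x):=\lim_{r\to0}\frac{\log m_1([x-r,x+r])}{\log r}$$
exists, where the interval is taken in the coordinate of $m_0$. It satisfies $\Delta(x)\geq1$ and $\lambda_1=\Delta(x)\lambda_0$. Moreover, there are $\delta>0$, times $t_n\to\infty$ with $t_{n+1}/t_n\to1$, and elements $g_n\in\Gamma$ such that, for $i=0,1$:}

\noindent (i) $\log D_ig_n(x)=(|\lambda_i|+o(1))\,t_n$;

\noindent (ii) {\em the functions $N_i(g_n^{-1})$ are uniformly bounded on the intervals $J_n$ of center $g_nx$ and $m_0$-radius $\delta$.}

\pf We may take $p\in\Omega$. The function $\int_0^\infty w_0(p(t),x)\,dt/w_0(p,x)$ is finite almost everywhere on $H$. By Birkhoff's theorem, it is bounded along the orbit at a sequence of times $-t_n$ with $t_{n+1}/t_n\to1$. Put $g_n:=\gamma_{-t_n}$. The lemma on distortion, applied to the path $g_np(t)$ for $-t_n\leq t\leq0$, gives (ii) for $i=0$. So both halves of $I_n:=g_n^{-1}J_n$ have $m_0$-measure $\asymp D_0g_n(x)^{-1}=e^{-(|\lambda_0|+o(1))t_n}$.

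Along this path, the length $|J_n|_{0,\cdot}$ has bounded integral in time. For each $\varepsilon>0$, it is therefore less than $\varepsilon$ outside a set of times of bounded measure. By compactness of $M$, the same holds for $|J_n|_{1,\cdot}$. By \eqref{bounds}, the oscillation of $\log D_1g_n^{-1}$ on $J_n$ is then $o(t_n)$, so that
$$m_1(I_n)=e^{-(\lambda_1\,\mathrm{sign}\lambda_0+o(1))\,t_n}.$$
Since $t_{n+1}/t_n\to1$, this shows that $\Delta(x)$ exists and equals $\lambda_1/\lambda_0$. By Lebesgue's differentiation theorem, $m_1(I_n)=O(m_0(I_n))$ for $m_0$-almost every $x$. Hence $\Delta(x)\geq1$.

In particular, $w_1(p(t),x)$ also decays exponentially. We can now choose the times $t_n$ again, bounding the integrals for $i=0$ and $i=1$ at once. This gives (i) and (ii). \eop

The function $\Delta$ is clearly $\Gamma$-invariant. We record one more consequence of the two lemmas. Along almost every orbit in $H$, the maps $\gamma_t$ have bounded distortion on a fixed interval around $x$, and their derivatives tend to $0$ there, in both coordinates. By Poincar\'e recurrence, some of them map this interval into itself. So {\em arbitrarily near $x$ there is a fixed point of an element of $\Gamma$ that is attracting and hyperbolic in both coordinates.}

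%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\head{II. On the part where the conjugacy is differentiable.}
When $R=X$, the next statement is Raby's theorem. In general, the derivative of the conjugacy may be unbounded near the boundary of $R$, and boundary terms appear.

\stat{Proposition (on the differentiable part).} {\em We have $\GV_{00}(R)=\GV_{11}(R)$.}

\pf By \eqref{equiv}, the function $A_1-A_0+\log(dm_1/dm_0)$ descends to $M_R$. Along an orbit of $Z$ it grows at the rate $\lambda_1-\lambda_0$, so Poincar\'e recurrence gives $\lambda_1=\lambda_0$ almost everywhere on $M_R$. Thus $\GV_{10}(R)=\GV_{00}(R)$. By symmetry, $\GV_{01}(R)=\GV_{11}(R)$. It remains to show that $\GV_{10}(R)=\GV_{01}(R)$, which we already know if $R=X$.

Otherwise, it suffices to treat the orbit $\Gamma J$ of one component $J=(a,b)$ of $R$. Let $\Gamma_J$ be its stabilizer, and consider the complete surface $L:=P/\Gamma_J$. The functions $p\mapsto|J|_{i,p}$ are integrable on $L$, because $M$ has finite volume. Let $u_i$ be their logarithms. The form $du_i$ is an average of the forms $dA_i(\cdot,y)$ with $y\in J$. By \eqref{bounds}, the closed forms
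$$\alpha_i:=dA_i(\cdot,a)-du_i,\qquad\beta_i:=dA_i(\cdot,b)-du_i$$
are bounded, and they are also bounded by $C|J|_{i,p}$. So they are integrable on $L$. By \eqref{parts},
\begin{equation}\label{bord}
\GV_{10}(\Gamma J)-\GV_{01}(\Gamma J)=\int_L\beta_1\wedge\beta_0-\alpha_1\wedge\alpha_0+du_1\wedge(\beta_0-\alpha_0)+(\beta_1-\alpha_1)\wedge du_0 .
\end{equation}

We claim that $\int_Ldu\wedge\beta=0$ whenever $du$ is bounded and $\beta$ is closed and integrable. If $u$ is bounded, this follows from Stokes' formula, using cut-off functions whose differentials tend uniformly to $0$. The general case follows by truncating $u$ and using dominated convergence. This disposes of the last two terms of \eqref{bord}.

Up to sign, the periods of $\alpha_i$ are given by the homomorphism $\gamma\mapsto\log D_i\gamma(a)$ on $\Gamma_J$. No element has $D_0\gamma(a)<1<D_1\gamma(a)$, since $a$ cannot be both attracting and repelling. A subgroup of $\RR^2$ that misses an open quadrant lies in a line, so the classes of $\alpha_0$ and $\alpha_1$ are linearly dependent. The claim then gives $\int_L\alpha_1\wedge\alpha_0=0$. In the same way, $\int_L\beta_1\wedge\beta_0=0$. \eop

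%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\head{III. Discreteness where the conjugacy is singular.}
Let $Y$ be the set of points of $X\setminus R$ whose leaf meets $H$ in a set of positive area. By \eqref{mean}, $\GV_{00}$ vanishes on the invariant subsets of $X\setminus(R\cup Y)$. After discarding an invariant $m_0$-null set, we may assume that every $x\in Y$ has the following properties:

\noindent -- it is a point of $m_0$-density of $X\setminus R$;

\noindent -- it admits elements $g_n$ as in the lemma on zooms;

\noindent -- it is not an isolated fixed point of any element of $\Gamma$.

\noindent Here and below, we omit the routine check that objects defined leaf by leaf are measurable.

The next lemma adapts the construction of local flows from elements close to the identity, due to Nakai \cite{Nk} and Rebelo \cite{Re}. It is essential to make it in both coordinates at once.

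\stat{Lemma (on the absence of small elements).} {\em Let $I$ be an open interval containing $x\in Y$. Suppose that $f_j\in\Gamma$ converge uniformly to the identity on $I$, and that $N_0f_j$ and $N_1f_j$ are uniformly bounded on $I$. Then $f_j(x)=x$ for large $j$.}

\pf Suppose that $f_j(x)\neq x$ for all $j$, and write $f=f_j$. The hypotheses imply that $D_if(x)\to1$. Keep the notation $I_n=g_n^{-1}J_n$, and put $r_{i,n}:=D_ig_n(x)^{-1}$. Both halves of $I_n$ have $m_i$-measure $\asymp r_{i,n}$.

Let $e_i$ be the $m_i$-distance from $x$ to $f(x)$, and let $\nu=\nu(j)$ be the largest index with $f(x)\in I_\nu$. Since $f(x)\notin I_{\nu+1}$, we have $\log e_i\sim-|\lambda_i|t_\nu$ for both values of $i$. Choose $n=n(j)$ with $t_n/t_\nu\to3/4$. Then
$$e_i/r_{i,n}\to0\qquad\mbox{and}\qquad r_{i,n}=o(e_i/r_{i,n}).$$
Let $y_i$ be the coordinate of $m_i$, centered at $x$ and divided by $r_{i,n}$. On bounded sets, $f$ reads
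$$y_i\longmapsto y_i+a_i+b_iy_i+O(r_{i,n}),\qquad\mbox{with }|a_i|=e_i/r_{i,n}\mbox{ and }b_i=D_if(x)-1 .$$
Put $\theta:=\max(|a_0|,|b_0|,|a_1|,|b_1|)$. Then $\theta\to0$ and $r_{i,n}=o(\theta)$. Along a subsequence, $(a_i+b_iy_i)/\theta$ converges to an affine vector field $V_i$, and $V_0$, $V_1$ are not both zero. By the convergence of Euler's scheme, $f^{\lfloor t/\theta\rfloor}$ converges in the coordinate $y_i$ to the flow of $V_i$ at time $t$.

Passing to a further subsequence, the intervals $J_n$ converge to an interval $J$. By (ii), we may also assume that the charts $y_i\circ g_n^{-1}$ converge to a chart on the interior of $J$, which is a $C^1$ diffeomorphism for the coordinate of $m_i$. So the maps $g_nf^{\lfloor t/\theta\rfloor}g_n^{-1}$ converge to a nontrivial local flow on $J$ that is affine in each of the two limit charts. Near a point moved by this flow, the time of the flow is a $C^1$ coordinate for both $m_0$ and $m_1$. Hence $J$ meets $R$.

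Since $R$ is open and invariant, and $g_n^{-1}$ has bounded distortion on $J_n$, the set $R$ fills a definite proportion of $I_n$. This is impossible at a point of density of $X\setminus R$. \eop

Fix $x\in Y$. By the third property of $Y$, the elements of the stabilizer $\Gamma_x$ are tangent to the identity up to order $3$ at $x$, in both coordinates. So the functions $w_i$, $s$, $\sigma$, taken at $x$, descend to the leaf $L_x:=P/\Gamma_x$. We multiply the length element of this leaf by
$$w:=w_0+w_1,$$
and we call $\varrho_x$ the resulting distance, a variant of Floyd's metric \cite{Fl}. {\em Bounded sets and Lipschitz functions on $L_x$ will always refer to $\varrho_x$, while areas and norms of forms refer to the Riemannian metric.} By \eqref{bounds}, the functions $w_i$ and $s$ are Lipschitz, and $\sigma$ is Lipschitz on bounded sets. For $r>0$, let
$$\Lambda_r:=\{\,r\leq w_0\leq er\,\}\subset L_x .$$
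The next proof uses the pigeonhole principle in the manner of Deroin, Kleptsyn and Navas \cite{DKN}.

\stat{Lemma (on counting).} {\em For every bounded set $\cB\subset L_x$ there is $C$ such that $\int_{\cB\cap\Lambda_r}w\;\area\leq C$ for all $r>0$.}

\pf The leaf is tiled by the images of the polygons $\gamma^{-1}\Omega$, one for each point $\gamma x$ of the orbit. For each tile meeting $\cB$, choose a representative $\gamma$ such that $\gamma^{-1}\Omega$ is joined to $\Omega$ by a path in $P$ of bounded $\varrho_x$-length. By the lemma on distortion, there is an interval $I$ around $x$ on which all these $\gamma$ have bounded distortion and bounded $N_i\gamma$, for $i=0,1$. On the tile of $\gamma$, we then have $w_i\asymp m_i(\gamma I)$. So it suffices to bound, independently of $r$, the multiplicity of the family of intervals $\gamma I$ that come from the tiles meeting $\cB\cap\Lambda_r$.

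Suppose that arbitrarily many of them, for the same $r$, have a common point. Rescale by $1/r$ around this point, in the coordinate of $m_0$, and apply the Arzel\`a--Ascoli theorem. We get pairs $\gamma,\gamma'$ with $\gamma x\neq\gamma'x$ such that $f:=\gamma'^{-1}\gamma$ is arbitrarily close to the identity on a fixed smaller interval $I'$ around $x$, with $\gamma I'\subset\gamma'I$. This inclusion and the bound on distortion show that $D_if$ is bounded on $I'$, for $i=0,1$. Hence so is $N_if=N_i\gamma-(N_i\gamma'\circ f)D_if$. Since $f(x)\neq x$, this contradicts the previous lemma. \eop

The proof also shows that $\cB\cap\{w_0\geq r\}$ meets finitely many tiles. Since $w_0$ is bounded on $\cB$, summing over the levels $r=e^{j}$, $j\in\ZZ$, gives
\begin{equation}\label{square}
\int_{\cB}w_0\,w\;\area<\infty .
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

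\head{IV. A measure at infinity on the leaves.}
Fix $x\in Y$. Let $\widehat L_x$ be the completion of $L_x$ for $\varrho_x$, and put $\partial L_x:=\widehat L_x\setminus L_x$. The functions $w_i$, $s$, $\sigma$ extend to $\widehat L_x$, and $w$ vanishes on $\partial L_x$.

Almost every $c\in\RR$ is a regular value of $s$. By \eqref{square} and the coarea formula, for almost every $c$ the level set $\{s=c\}$ also has finite $\varrho_x$-length inside each bounded set. Its components are orbits of $Z$, either circles or properly embedded lines. Each end of such a line either eventually leaves every bounded set, or has finite $\varrho_x$-length and converges to a point $\xi\in\partial L_x$ with $s(\xi)=c$. We give a convergent end the sign $+$ if $Z$ points towards it, and the sign $-$ otherwise.

Let $\cB$ be a bounded subset of $\widehat L_x$ and $\cB'\subset L_x$ its $1$-neighborhood. For all small $r$, an end that converges to a point of $\cB$ crosses $\Lambda_r$ inside $\cB'$. By \eqref{bounds}, each crossing has Riemannian length at least $1/C$. By Fatou's lemma, the coarea formula and the lemma on counting,
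$$\int_\RR\#\{\mbox{ends of }\{s=c\}\mbox{ converging to a point of }\cB\}\,dc\;\leq\;C\liminf_{r\to0}\int_{\cB'\cap\Lambda_r}|ds|\;\area\;<\;\infty .$$
Let $n(\xi)$ be the sum of the signs of the ends that converge to $\xi$. We obtain a signed measure
$$\mu_x:=\int_\RR\Big(\sum_{s(\xi)=c}n(\xi)\,\delta_\xi\Big)\,dc$$
on $\partial L_x$, which is finite on bounded sets. Its total variation $|\mu_x|$ is given by the same formula with $|n(\xi)|$. If $F$ is Lipschitz with bounded support, integrating $dF$ along the level curves gives
\begin{equation}\label{stokes}
\int F\,d\mu_x=\int_{L_x}dF\wedge ds ,
\end{equation}
and the right side converges absolutely by \eqref{square}.

By the lemma on zooms, the contracting end of almost every orbit in $H$ has finite $\varrho_x$-length. By Atkinson's theorem, almost every orbit outside $H$ has no convergent end. So, for almost every $x\in Y$ and almost every $c$, the convergent ends are exactly the contracting ends of the orbits in $H$, and their sign is that of $-\lambda_0$. For almost every $z\in H\cap M_Y$, we denote by $\xi(z)$ the limit of the contracting end of its orbit.

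An element $\gamma$ identifies $L_x$ with $L_{\gamma x}$. It changes the distance by a bounded factor, and multiplies $ds$ by a constant. Hence the set
$$Y_*:=\{x\in Y:\mu_x\neq0\}$$
is invariant.

\stat{Lemma (on cancellation).} {\em If $B\subset Y\setminus Y_*$ is an invariant Borel set, then $\GV_{00}(B)=0$.}

\pf Let $W$ be the set of points $(p,x)\in H\cap M_B$ such that $A_0(p(t),x)<A_0(p,x)$ for all $t>0$. We give $W$ the finite measure
$$\tau:=|dA_0(Z)|\,\vol=|dA_0\wedge ds|\,dm_0 .$$
Along a typical orbit in $H\cap M_B$, the function $A_0$ takes each real value a last time. It thus maps the part of the orbit lying in $W$ bijectively onto $\RR$, and it sends $|dA_0(Z)|\,dt$ to Lebesgue measure. So the time average of $1_W|dA_0(Z)|$ is $|\lambda_0|$. By Birkhoff's theorem and \eqref{mean},
$$\GV_{00}(B)=\int_W\mathrm{sign}(\lambda_0)\;d\tau .$$

Call two points of $W$ equivalent if they lie in the same leaf $L_x$, have the same value of $A_0(\cdot,x)$, and have the same limit $\xi$. They then have the same value of $s$. A class contains exactly one point of each orbit that converges to $\xi$. So almost every class is finite, and the sum of $\mathrm{sign}(\lambda_0)$ over it is $-n(\xi)=0$.

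This equivalence relation preserves $\tau$. Indeed, by Sard's theorem in each leaf, we may discard the classes that contain a zero of $dA_0\wedge ds$. Near any other point of $P\times X$, the map $(p,x)\mapsto(A_0,s,x)$ is a local homeomorphism, and $\tau$ is the pullback of the product of Lebesgue measure and $m_0$. Equivalent points have lifts with the same image. The relation is therefore covered by countably many partial maps that preserve $\tau$.

Consequently, the integral does not change if we replace $\mathrm{sign}(\lambda_0)$ by its average over each class. This average is zero. \eop

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\head{V. From the measure at infinity to a projective structure.}
The value $\sigma(\xi)$ is the Schwarzian derivative at $x$ of the chart that linearizes the contraction towards $\xi$. As in Ghys's proof of rigidity \cite{Gh93}, we want it to be independent of $\xi$. No regularity of the boundary is available here. We use instead that $d\sigma$ is quadratic in $w_0$, while $\mu_x$ behaves like a sum of lengths of curves.

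\stat{Lemma (on atoms).} {\em For $x\in Y$, there is a countable set $E\subset\RR$ such that $\sigma(\xi)\in E$ for $|\mu_x|$-almost every $\xi$.}

\pf Let $\theta_r$ be a cut-off function of $A_0-\log r$ that equals $0$ where $w_0\leq r$ and $1$ where $w_0\geq er$. Its differential is uniformly bounded and supported in $\Lambda_r$. If $F$ is Lipschitz with bounded support $\cB$, then $\theta_rF$ has compact support in $L_x$. By Stokes' formula, \eqref{bounds} and the lemma on counting,
$$\Big|\int\theta_r\,dF\wedge d\sigma\Big|=\Big|\int F\,d\theta_r\wedge d\sigma\Big|\leq C\int_{\cB\cap\Lambda_r}w_0^2\;\area\leq Cr .$$
Letting $r\to0$, which \eqref{square} allows, we get
\begin{equation}\label{horiz}
\int_{L_x}dF\wedge d\sigma=0 .
\end{equation}

Now fix a Lipschitz function $\chi$ with bounded support $\cB$. For $\varphi\in C_c^\infty(\RR^2)$, put $\Phi:=\varphi(s,\sigma)$, and write $\varphi_s,\varphi_\sigma$ for the partial derivatives evaluated at $(s,\sigma)$. We have
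$$d\chi\wedge d\Phi=d(\chi\varphi_s)\wedge ds+d(\chi\varphi_\sigma)\wedge d\sigma .$$
By \eqref{stokes} and \eqref{horiz}, the integral of the right side is $\int\chi\varphi_s\,d\mu_x$. For the left side, we use the same cut-off functions:
$$\Big|\int\theta_r\,d\chi\wedge d\Phi\Big|=\Big|\int\Phi\,d\theta_r\wedge d\chi\Big|\leq C\|\varphi\|_\infty\int_{\cB\cap\Lambda_r}w\;\area\leq C\|\varphi\|_\infty ,$$
where $C$ depends only on $x$ and $\chi$. Let $\nu$ be the image of $\chi\mu_x$ under $(s,\sigma)$, a compactly supported measure on $\RR^2$. We have shown that its distributional derivative $\pi$ in the first variable is a finite measure.

By the definition of $\mu_x$, we can write $\nu=\int\delta_c\otimes\nu_c\,dc$, where almost every $\nu_c$ is a finite sum of atoms. On the other hand, integrating $\pi$ gives $\nu_c=\pi((-\infty,c]\times\cdot\,)$ for almost every $c$. So the atoms of $\nu_c$ lie in the countable set $E_\chi$ of atoms of the second marginal of $|\pi|$. Thus $\nu$ is concentrated on $\RR\times E_\chi$.

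Finally, let $\chi$ run over a countable family that is large enough to determine measures, and let $E$ be the union of the sets $E_\chi$. Then $\int_{\{\sigma\notin E\}}\chi\,d\mu_x=0$ for all these $\chi$. Hence $\mu_x$ vanishes on $\{\sigma\notin E\}$. \eop

Let $H_*$ be the set of points $z\in H\cap M_Y$ with $n(\xi(z))\neq0$. It is invariant under the flow. It meets $L_x$ in a set of positive area for almost every $x\in Y_*$. Moreover, $\xi$ sends the class of the area on $H_*\cap L_x$ to the class of $|\mu_x|$.

\stat{Lemma (on constancy).} {\em For almost every $x\in Y_*$, the function $\sigma$ is $|\mu_x|$-almost everywhere equal to a constant $\bar\sigma(x)$.}

\pf We use the following density theorem \cite[2.10.19]{Fe}. If a locally finite Borel measure on a separable metric space vanishes on a Borel set $T$, then it gives mass $o(r)$ to the ball of radius $r$ around $\xi$, for $\mathcal H^1$-almost every $\xi\in T$. Here $\mathcal H^1$ is the one-dimensional Hausdorff measure. Since $s$ is Lipschitz, it sends $\mathcal H^1$-null sets to Lebesgue-null sets, so $\mathcal H^1$-null sets are $|\mu_x|$-null. For each $e\in E$, apply the theorem to $T=\{\sigma=e\}$ and to the restriction of $|\mu_x|$ to the complement of $T$. We get, for $|\mu_x|$-almost every $\xi$,
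\begin{equation}\label{dens}
|\mu_x|\big\{\xi':\ \varrho_x(\xi,\xi')\leq r,\ \sigma(\xi')\neq\sigma(\xi)\big\}=o(r).
\end{equation}

For $z=(p,x)\in H_*$, let $\varrho_z$ be the distance on $\widehat L_x$ given by the weight $w_0/w_0(z)+w_1/w_1(z)$. For $\kappa>0$, put
$$F_\kappa(z):=\frac1{w_0(z)}\,|\mu_x|\big\{\xi':\ \varrho_z(\xi(z),\xi')\leq\kappa,\ \sigma(\xi')\neq\sigma(\xi(z))\big\},\qquad 
Q(z):=\sup_{I\ni x}\frac{|I|_{1,p}}{|I|_{0,p}} .$$
By \eqref{equiv}, both are well-defined functions on $H_*\subset M$. The maximal function $Q$ is finite almost everywhere.

Let $z(t)=(p(t),x)$ be a typical orbit in $H_*$. By the lemma on distortion, there is an interval $I\ni x$ with $|I|_{i,p(t)}\asymp w_i(z(t))$ for all $t\geq0$. At the times when $Q(z(t))$ is below a given bound, we therefore have $w_1(z(t))\leq Kw_0(z(t))$, for some $K\geq1$ independent of $t$. At these times $\varrho_x\leq Kw_0(z(t))\,\varrho_{z(t)}$. Since $w_0(z(t))\to0$, \eqref{dens} shows that $F_\kappa(z(t))\to0$ along these times.

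By Poincar\'e recurrence, $F_\kappa=0$ almost everywhere on $H_*$. Letting $\kappa\to\infty$ proves the lemma. \eop

By \eqref{equiv}, the function $\bar\sigma$ satisfies, almost everywhere on $Y_*$,
\begin{equation}\label{conn}
\bar\sigma(x)=\bar\sigma(\gamma x)\,D_0\gamma(x)^2+\cS\gamma(x).
\end{equation}

\stat{Lemma (on continuity).} {\em If $m_0(Y_*)>0$, there is a nonempty invariant open set $U$, contained in $Y_*$ up to a null set, on which $\bar\sigma$ agrees almost everywhere with a continuous function.}

\pf Choose $K$ so large that, for $T:=\{y\in Y_*:|\bar\sigma(y)|\leq K\}$, the set $H\cap(\Omega\times T)$ has positive measure. By Egorov's theorem, there is $T'\subset T$ with the same property such that the proportion of $T$ in the intervals that meet $T'$ tends to $1$, uniformly, as their length tends to $0$. Take a typical orbit that starts in $H\cap(\Omega\times T')$ and returns there at times $t_n\to+\infty$.

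By the lemma on distortion and \eqref{bounds}, there is an interval $I$ around $x$ on which $\sigma(p(t),\cdot)$ converges uniformly to a continuous function $\sigma_\infty$. The intervals $\gamma_{t_n}I$ shrink, they meet $T'$, and $\gamma_{t_n}$ has bounded distortion on $I$. So almost every $y\in I$ satisfies $\gamma_{t_n}y\in T$ for infinitely many $n$. Such a $y$ lies in $Y_*$, and for these $n$ the identities \eqref{equiv} and \eqref{conn} give
$$\bar\sigma(y)-\sigma(p(t_n),y)=D_0\gamma_{t_n}(y)^2\,\big(\bar\sigma(\gamma_{t_n}y)-\sigma(\gamma_{t_n}p(t_n),\gamma_{t_n}y)\big)\longrightarrow0 .$$
Hence $\bar\sigma=\sigma_\infty$ almost everywhere on $I$. By \eqref{conn}, we can take $U:=\Gamma I$. \eop

For the continuous version, \eqref{conn} holds everywhere on $U$. The local solutions $\phi$ of $\cS\phi=\bar\sigma$ therefore form a $C^3$ atlas on $U$ in which $\Gamma$ acts by M\"obius maps.

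%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\head{VI. On the projective case.}
We denote by $\bar\Gamma$ the image of $\Gamma$ in the group of homeomorphisms of $X$.

\stat{Proposition (on the singular part).} {\em Suppose that $\GV_{00}(B)\neq0$ for some invariant Borel set $B\subset X\setminus R$. Then, after a $C^3$ change of the coordinate of $m_0$, the group $\bar\Gamma$ is a discrete subgroup of some $\PSL^{(k)}$.}

\pf By the lemma on cancellation, $m_0(Y_*)>0$. Let $U$ be the open set obtained above and $J$ one of its components. The set $H\cap M_{\Gamma J}$ has positive measure.

\vspace{0.1cm}

{\em There is no invariant measurable affine connection on $\Gamma J$.} We mean a measurable function $a$ such that $a(x)=a(\gamma x)D_0\gamma(x)+N_0\gamma(x)$ almost everywhere. If it existed, $(s-a)/w_0$ would descend to $M_{\Gamma J}$. Along an orbit in $H$, its numerator is constant and its denominator tends to $0$. By Poincar\'e recurrence, we would have $s(p,x)=a(x)$ almost everywhere on $H\cap M_{\Gamma J}$. This is impossible, since $ds\neq0$ on $H$.

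\vspace{0.1cm}

{\em The projective structure is complete.} If $J\neq X$, put $\widetilde J:=J$ and let $G$ be its stabilizer. If $J=X$, let $\widetilde J$ be the universal cover and $G$ the group of all lifts of elements of $\Gamma$. The developing map embeds $\widetilde J$ in the universal cover of $\RR P^1$, and $G$ acts by lifts of M\"obius maps. The image of $G$ in $\PSL(2,\RR)$ is non-elementary. Indeed, a group that preserves a point or a pair of points of $\RR P^1$, or a point of the hyperbolic plane, preserves an affine connection off a finite set, and this would give a connection on $\Gamma J$. A finite endpoint of the developed interval would be fixed by $G$. So the developing map is onto.

\vspace{0.1cm}

{\em We have $J=X$.} By the last remark of \S I, some $\gamma$ has a fixed point in $J$ that is attracting and hyperbolic in both coordinates. If $J\neq X$, then $\gamma\in G$ commutes on $J$ with the deck transformations over $\RR P^1$. So it has infinitely many fixed points with the same multiplier, and they accumulate at an endpoint of $J$. This is impossible, since the derivative is continuous and equals $1$ at an accumulation point of fixed points.

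The deck transformation of $\widetilde J\to X$ commutes with the non-elementary group $G$, so it projects to the identity of $\PSL(2,\RR)$. Thus $X$ is the $k$-fold cover of $\RR P^1$ for some $k$, and $\bar\Gamma\subset\PSL^{(k)}$.

\vspace{0.1cm}

{\em The group $\bar\Gamma$ is discrete.} Otherwise its image in $\PSL(2,\RR)$ is dense, being non-elementary. By Selberg's lemma, this image has a torsion-free subgroup of finite index. That subgroup is still dense, so it contains an elliptic element of infinite order. Hence some $f\in\Gamma$ has irrational rotation number, and the action is minimal. For a $C^3$ diffeomorphism with irrational rotation number, the iterates $f^{q_n}$ at the denominators of the convergents tend to the identity in class $C^1$ \cite{Yo}. This applies in both coordinates.

Let $o$ be the fixed point of the element $\gamma$ above, with multipliers $\ell_0,\ell_1<1$. By Sternberg's theorem, we can linearize $\gamma$ on the basin of $o$ in both coordinates. The change of coordinates becomes a homeomorphism $\psi$ of $\RR$ with $\psi(\ell_0y)=\ell_1\psi(y)$. Choose $j_n\to\infty$ so that $\gamma^{-j_n}f^{q_n}(o)$ stays in a compact subset of the basin that misses $o$. A subsequence of $\gamma^{-j_n}f^{q_n}\gamma^{j_n}$ converges to a nontrivial translation in both linear coordinates. So $\psi(y+a)=\psi(y)+b$ with $a,b\neq0$, and $\psi(y)/y\to b/a$ at infinity. Together with $\psi(\ell_0^{-j}y)=\ell_1^{-j}\psi(y)$, this forces $\psi$ to be linear. Thus $R\neq\emptyset$, and $R=X$ by minimality. This contradicts the hypothesis on $B$. \eop

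To finish, we must show that in the cocompact case the second action is projective too. For $k=1$ this also follows from \cite{Gh93}.

\stat{Lemma (on cocompact groups).} {\em Suppose that $\bar\Gamma$ is discrete and cocompact in $\PSL^{(k)}$, for a coordinate that is $C^3$ equivalent to that of $m_0$. Given $x\in X$ and $\kappa>0$, there is an interval $I$ around $x$ on which the elements $\gamma$ with $D_0\gamma(x)\leq1$ and $|N_0\gamma(x)|\leq\kappa$ have uniformly bounded distortion in the coordinate of $m_1$.}

\pf In a projective chart centered at $x$, let $a_t(y):=e^{-t}y$ and $n_u(y):=y/(1+uy)$, so that $a_tn_ua_{-t}=n_{e^tu}$. There are $\kappa'\geq1$ and a compact set $\cK\subset\PSL^{(k)}$ such that each element in the statement lies in some set $\cK a_tn_u$ with
$$t\in\mathbb N,\qquad u\in e^{-t}\ZZ\cap[-\kappa',\kappa'].$$
By cocompactness, we can enlarge $\cK$ so that each of these sets contains an element $\gamma(t,u)$ of $\bar\Gamma$.

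On a small interval $I$ around $x$, the element $\gamma(t,u)$ has $D_0\asymp e^{-t}$ and bounded $N_0$. If $\gamma(t,u)I$ meets $\gamma(t,u')I$, then $\gamma(t,u)^{-1}\gamma(t,u')$ has a bounded $2$-jet at some point, with derivative bounded below. By discreteness, it belongs to a fixed finite set. Also, for fixed $t$, a given element equals $\gamma(t,u)$ for a bounded number of values of $u$. So these intervals have bounded multiplicity, and
\begin{equation}\label{horo}
\sum_um_1\big(\gamma(t,u)I\big)\leq C\qquad\mbox{for every }t .
\end{equation}
For $v\in[0,1]$, put $u_t(v):=e^{-t}\lfloor e^tv\rfloor$. By \eqref{horo}, the integral over $v$ of $\sum_tm_1(\gamma(t,u_t(v))I)$ is at most $C\sum_te^{-t}$. Fix $v$ for which this sum is finite.

An element of $\bar\Gamma\cap\cK a_tn_u$ is now reached from $\gamma(0,u_0(v))$ by the following chain. First follow the elements $\gamma(j,u_j(v))$ for $j\leq t$. Then, with $t$ fixed, move the second index from $u_t(v)$ to $u$ by steps of $e^{-t}$. Make one last step to the given element. Each step is a left multiplication by an element of a fixed finite set. The sum of the $m_1$-lengths of the images of $I$ along the chain is bounded. Denjoy's estimate then bounds the distortion. \eop

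\noindent{\bf End of the proof of Theorems A and B.} Suppose first that $\GV_{00}$ and $\GV_{11}$ both vanish on all invariant Borel subsets of $X\setminus R$. Then $\GV_{00}(X)=\GV_{11}(X)$ by \S II, and this number is zero if $R$ is empty.

Otherwise, exchanging the two actions if necessary, the proposition on the singular part applies. If the discrete group $\bar\Gamma$ is not cocompact, it is virtually free, so $H^2(\bar\Gamma;\RR)=0$. Both classes are pulled back from $\bar\Gamma$, so both vanish.

Assume now that $\bar\Gamma$ is cocompact. Its action is minimal, and ergodic for $m_0$. Hence $R=\emptyset$, $\GV_{00}(X)\neq0$, and $\Delta$ is constant almost everywhere.

We claim that $\lambda_1=0$ along almost every orbit of $Z$ with $\lambda_0=0$. By Atkinson's theorem, there are times $t\to+\infty$ with $D_0\gamma_t(x)\asymp1$. Since $s$ is constant along the orbit, \eqref{equiv} shows that $N_0\gamma_t(x)$ is bounded at these times. By discreteness, these $\gamma_t$ take finitely many values in $\bar\Gamma$, and the claim follows. With the lemma on zooms, \eqref{parts} and \eqref{mean}, we get
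$$\GV_{01}(X)=\GV_{10}(X)=\Delta\cdot\GV_{00}(X)\neq0 .$$

Consider now the flow obtained by exchanging the roles of $m_0$ and $m_1$. Denote by $\vol'$, $\lambda_i'$ and $\Delta'$ the corresponding objects. Along a typical orbit with $\lambda'_0\neq0$, followed in the direction in which $w_0$ decays, the lemma on distortion shows that $D_0\gamma_t(x)\to0$ and that $N_0\gamma_t(x)$ is bounded. It also shows that the images of a small interval $I$ around $x$ shrink. By the lemma on cocompact groups, $D_1\gamma_t(x)\asymp m_1(\gamma_tI)\to0$. So $\lambda_1'\neq0$, by Atkinson's theorem. The lemma on zooms then gives
$$0\neq\GV_{01}(X)=\int_M\lambda_0'\,d\vol'=\int_{\{\lambda_1'\neq0\}}\Delta'(x)\,\lambda_1'\,d\vol' .$$
Since $\Delta'$ is $\Gamma$-invariant, $\GV_{11}$ cannot vanish on all invariant Borel sets. The proposition on the singular part therefore applies to $m_1$ as well. In this second coordinate, $\bar\Gamma$ is a discrete subgroup of some $\PSL^{(k')}$, and it is cocompact because it is not virtually free.

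An element of $\PSL^{(k)}$ with an attracting fixed point has exactly $2k$ fixed points, so $k'=k$. For actions through $\PSL(2,\RR)$, the Godbillon--Vey number is a universal multiple $c$ of the Euler number (see \cite{Th,Gh89}). Passing to the $k$-fold cover multiplies the former by $k$ and divides the latter by $k$. So both of our Godbillon--Vey numbers equal $ck^2$ times the Euler number of the action on $X$. This proves Theorem A.

For Theorem B, choose a surjection from $\pi_1(\Sigma)$ onto the group such that $\GV_{00}(X)\neq0$. If $R$ is empty, only the last of the cases above can occur. \eop

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\head{VII. Some final comments.}
For minimal actions, Theorem B becomes a global rigidity statement.

\stat{Corollary.} {\em Let $\rho$ be a minimal $C^3$ circle action of a finitely generated group, with $\gv(\rho)\neq0$. Suppose that $\rho$ is not $C^3$ conjugate to an action whose image is a discrete cocompact subgroup of some $\PSL^{(k)}$. Then every topological conjugacy from $\rho$ to another $C^3$ action is a $C^3$ diffeomorphism.}

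\pf By Theorem B and minimality, the conjugacy is a $C^1$ diffeomorphism. By \eqref{mean}, $H$ has positive measure for a suitable surface, so some element has a hyperbolic fixed point. A hyperbolic germ of class $C^3$ is $C^3$ linearizable (see \cite[\S3.6]{Na11}), and a $C^1$ conjugacy between linear contractions is linear. So the conjugacy is $C^3$ on an open set, hence everywhere by minimality. \eop

\noindent{\bf Remark.} The question in \cite{Na18} is asked in class $C^2$, and we do not settle that case. The third derivative is used in an essential way in \S V, where the Schwarzian derivative is evaluated at a point. In class $C^2$ one could try to use cross-ratios instead. But these are not invariant under the stabilizer of $x$, whose elements may be trivial on a Cantor set of positive measure without being trivial near it.

\vspace{0.2cm}

\noindent{\bf Remark.} In the language of foliations, Theorem A gives the invariance of the Godbillon--Vey number of $C^3$ foliated circle bundles over closed surfaces, under topological isomorphisms of foliated bundles. We do not prove it for arbitrary foliations of codimension one. Sections III to V use only the holonomy along leaves. However, \S II uses the product structure of the suspension, and \S VI uses that the projective structure lives on an open subset of a circle.

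\end{document}
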